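\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gap}{gap}

\title{Non-zero Lyapunov exponents for a gas of particles with a smooth pair interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $N\ge2$ identical particles on a flat torus of dimension $d\ge2$, interacting through a pair potential. Hard balls are known to form a hyperbolic system, but smoothing the hard core destroys their invariant cones and can create elliptic islands. We prove that there are $C^\infty$ pair potentials for which all the non-trivial Lyapunov exponents are non-zero on a proportion at least $1-\eps$ of an energy window. In particular, the Kolmogorov--Sinai entropy of the gas is positive, and many energy levels carry ergodic components of positive measure. The potentials are small, time-independent random perturbations of a steep repulsive potential. The main step is a lower bound for the spectral gap of the Jacobi operator along a typical trajectory.
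\end{abstract}

\section{Introduction}

\paragraph*{Framework.}
Let $d\ge2$, $N\ge2$ and $\T^d=\R^d/\mathbb{Z}^d$. We consider $N$ particles of unit mass in $\T^d$, with total momentum zero, modulo common translations. The configuration space is the flat torus $(\T^d)^N/\T^d$. Its tangent space $Z=\{v\in(\R^d)^N:\sum v_i=0\}$ has dimension $n=d(N-1)$. We write $q_{ij}=q_i-q_j$, and use the same notation for vectors of $Z$. An even function $V\in C^\infty(\T^d)$ defines the Hamiltonian
\[
H(q,v)=\tfrac12|v|^2+U(q),\qquad U(q)=\sum_{i<j}V(q_{ij}).
\]
Its flow $\Phi^t$ preserves the normalized Lebesgue measure $\mu_V$ on $\{\frac12\le H\le1\}$. The Lyapunov exponents of $\Phi^t$ are $\pm\lambda_1,\dots,\pm\lambda_n$, with $\lambda_1\ge\dots\ge\lambda_n\ge0$. The direction of the flow forces $\lambda_n=0$. Thus a trajectory is hyperbolic exactly when $\lambda_{n-1}>0$.

Fix $b\in(0,\frac12)$ so small that the configurations of $N$ disjoint closed balls of diameter $b$ form a non-empty connected set. Let $W=2$ on $(-\infty,-1]$, $W=0$ on $[0,\infty)$, and
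\[
W(x)=\frac{2}{1+\exp\left(-\frac1x-\frac1{1+x}\right)}\qquad(-1<x<0).
\]
For small $w>0$, the \emph{soft sphere} potential $V_w=W((|\cdot|-b)/w)$ is smooth, radial and repulsive. In our energy window, its flow approaches that of hard balls as $w\to0$.

Hard balls are hyperbolic almost everywhere. It is a long-standing question whether this survives when the hard core is replaced by a smooth interaction; see the introduction of \cite{RT} for a discussion. To our knowledge, for $N\ge3$ no smooth pair potential was known to give even one positive exponent on a set of positive measure.

\paragraph*{Statement of the results.}

\begin{thm}\label{main}
For every $\eps>0$ there exists $c>0$ such that, for every small enough $w$, there is an even potential $V\in C^\infty(\T^d)$ satisfying
\[
\mu_V(\lambda_{n-1}\ge c)\ge1-\eps
\qquad\text{and}\qquad
\|V-V_w\|_{C^m}\le C_mw^m\quad\text{for all }m,
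\]
with $C_m$ independent of $w$. The random potential of Section~\ref{s:pot} has these properties with probability tending to $1$ as $w\to0$.
\end{thm}

\begin{cor}[Positive entropy]\label{c:ent}
For such a potential, the Kolmogorov--Sinai entropy of $\Phi^1$ with respect to $\mu_V$ is at least $(1-\eps)(n-1)c$.
\end{cor}

\begin{cor}[Ergodic components]\label{c:erg}
For such a potential, there is a set of energies $E\in[\frac12,1]$ of positive Lebesgue measure with the following property. A subset of $\{H=E\}$ of microcanonical measure at least $1-\eps$ is a countable union of hyperbolic ergodic components of positive measure.
\end{cor}

\begin{rems}\leavevmode
\begin{itemize}
\item The potential is chosen once. The dynamics is deterministic and autonomous, and the same $V$ acts between all pairs.
\item Invariant tori carrying quasi-periodic motion are not excluded, but their total measure is at most $\eps$.
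\item The perturbation $V-V_w$ is neither radial nor of finite range, and it depends on $N$. We do not prove the result for $V_w$ itself, and our bounds are not uniform in $N$.
\end{itemize}
\end{rems}

\paragraph*{Related works.}
The ergodic theory of hard balls starts with Sinai \cite{Sin}. Hyperbolicity for any number of balls was proved by Sim\'anyi and Sz\'asz \cite{SS} for typical masses, and by Sim\'anyi \cite{Sim} in general. We use the latter result.

The closest results for soft interactions concern one particle among fixed scatterers, which covers $N=2$. Donnay and Liverani \cite{DL}, following work of Sinai, Kubo and Knauf, found potentials on $\T^2$ with positive entropy and ergodic energy levels, including smooth ones. B\'alint and T\'oth \cite{BT} proved hyperbolicity for certain soft billiards in higher dimension. These proofs use invariant cones and rest on a fine control of the scattering by one potential well. In the opposite direction, smoothing creates elliptic islands in dispersing billiards \cite{TR} and for two particles \cite{Don}. Rom-Kedar and Turaev \cite{RT} found KAM-stable motions of any number of repelling particles in a container.

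Positive entropy in the presence of islands is known for some maps of surfaces. Berger and Turaev \cite{BeT} obtained it by perturbing area-preserving maps, and convex billiard tables are treated in \cite{Bil}. It was recently proved for the standard map at large parameters by OpenAI \cite{OAI}, and in quantitative form by Slijep\v{c}evi\'c \cite{Sli}. These two papers follow a truncated growth rate along dyadic times, as we do in Section~\ref{s:concl}. Their estimates are two-dimensional and we do not use them. For noise that is renewed at each step, see \cite{BXY}.

Several of our tools are classical. Passing from a Wegner estimate \cite{Weg} and a first scale to Lyapunov exponents is familiar for ergodic Schr\"odinger operators \cite{Kru}. Chulaevsky \cite{Chu} obtained such estimates from a potential with independent random coefficients at all scales. There the underlying dynamics does not depend on the potential, whereas here it does. Section~\ref{s:near} adapts Yomdin's reparametrizations \cite{Yom}, with a subexponential cost in the analytic case as in \cite{BLY}. The monotone quadratic form of Section~\ref{s:first} comes from \cite{Woj,SC}.

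\paragraph*{About the proof.}
Up to a time $T_0$, which is a small power of $1/w$, most trajectories behave like those of hard balls. The difficulty is that the expansion gained over one time interval may be cancelled over the next. A large cancellation produces a very small eigenvalue of the Jacobi operator. So it is enough to show that, on an interval of length $T$, eigenvalues smaller than $\exp(-T^{0.7})$ are unlikely.

For a fixed curve this would be a Wegner estimate: one increases the Hessian of $V$ along the curve, and the eigenvalues move. But changing $V$ also changes the trajectory. We therefore use two perturbations. The first is carried by small \emph{discs} and serves to steer the trajectory. The second consists of much thinner \emph{ridges} and changes the Hessian. We use the discs to compensate for the force exerted by the ridges.

Steering could fail, because a trajectory may cross the same disc several times and the effects of these crossings could cancel. We do not try to exclude such returns. We prove instead that, for a typical trajectory, two crossing points that are close also have nearly the same derivative with respect to all the parameters. Their effects then add up.

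\paragraph*{Outline of the paper.}
Section~\ref{s:set} defines the random potential and collects the properties of typical trajectories. Section~\ref{s:near} proves the estimate on nearby crossings. Theorem~\ref{main} is proved in Section~\ref{s:proof}, and its corollaries in Section~\ref{s:cor}.

\section{Random pair potentials}\label{s:set}

\subsection{General setting}

Let $T_0=w^{-c_0}$ and $T_k=T_{k-1}^{6/5}$. The small constant $c_0>0$ is fixed in Section~\ref{s:first}, independently of the rest of the construction. We always assume that $w$ is small enough. The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on $d,N,b$ and on exponents already chosen, but not on $w$ or $k$.

When a level $k\ge1$ is fixed, we write $T=T_k$, $L=T^{1/2}$ and
\[
r=e^{-T^{0.60}},\quad h=e^{-T^{0.62}},\quad a=e^{-T^{0.64}},\quad
\ell=e^{-T^{0.66}},\quad A=e^{-T^{0.68}},\quad \delta=e^{-T^{0.70}}.
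\]
Each of these six numbers is smaller than any fixed power of the previous one. Moreover $r\ll T^{-CT^{0.55}}$ and $1/w\le T^C$. We also use
\[
M=\lceil T^{3\gamma_1}\rceil,\qquad \eta_0=T^{-\gamma_2},\qquad \eta=T^{-\gamma_3},
\]
where the large constants $\gamma_1,\gamma_2,\gamma_3$ will be chosen in this order.

\subsection{The random potential}\label{s:pot}

We write points of $\T^d$ as $(x,y)\in\T\times\T^{d-1}$, so that $q_{ij}=(x_{ij},y_{ij})$. All the random objects below are independent.

\paragraph*{Discs.}
The \emph{screens} of level $k$ are the hypersurfaces $\{x=x_m\}$, where $x_m=(m+\frac14)/M$ and $0\le m<M$. The \emph{slab} of a screen is $\{-h^2\le x-x_m\le0\}$. Take a Poisson process of intensity $Th^{1-d}$ on the union of the screens. Each of its points $(x_m,y_\iota)$ is the center of a \emph{disc} of radius $h$, and receives a \emph{label} $\xi_\iota$, uniform in $[-1,1]^{2d-2}$. We view $\xi_\iota$ as the list of coefficients of a linear combination $f_{\xi_\iota}(y)$ of the functions $\cos2\pi y^\alpha$ and $\sin2\pi y^\alpha$, $1\le\alpha<d$. Set $\chi=-W'/2$ and $\beta(s)=\frac12W((s-1-\eta)/\eta)$. Then $\int\chi=1$, $\beta=1$ on $[0,1]$, and $\beta=0$ on $[1+\eta,\infty)$. Define
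\[
G_k^{\rm disc}(x,y)=\sum_\iota \frac a{h^2}\,\chi\Big(\frac{x-x_m}{h^2}\Big)\,\beta\Big(\frac{|y-y_\iota|}h\Big)f_{\xi_\iota}(y)
\]
if there are at most $h^{-d}$ discs, and $G_k^{\rm disc}=0$ otherwise. The second case has probability at most $MTh$.

\paragraph*{Ridges.}
Let $(p,e)$ run over an $\ell^2$-dense subset of $\T^d\times\mathbb{S}^{d-1}$ with at most $\ell^{-C}$ elements. Define functions on $\T^d$ by
\[
u_{p,e}(p')=\sum_{\alpha=1}^de^\alpha\sin2\pi(p'^\alpha-p^\alpha),\qquad g_{p,e}=\ell\sqrt{\ell^2+u_{p,e}^2}.
\]
With $u=u_{p,e}$, we have
\begin{equation}\label{ridge}
\|g_{p,e}\|_{C^1}\le C\ell,\qquad
\nabla^2g_{p,e}=\frac{\ell^3}{(\ell^2+u^2)^{3/2}}\,\nabla u\otimes\nabla u+O(\ell).
\end{equation}
Let $G_k^{\rm ridge}=A\sum\theta_{p,e}\,g_{p,e}$, with the $\theta_{p,e}$ uniform in $[0,1]$.

\medskip
Put $G_k=G_k^{\rm disc}+G_k^{\rm ridge}$ and
\[
V=V_w+\sum_{k\ge1}\big(G_k+G_k(-\,\cdot)\big).
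\]
Thus $G_k$ contributes $G_k^\sharp$ to $U$, where $G^\sharp(q)=\sum_{i\ne j}G(q_{ij})$. The $C^m$ norm of $G_k$ is at most $C_m(ah^{-C(m+1)}+A\ell^{-C(m+1)})$. Hence, for every realization,
\begin{equation}\label{small}
\|V-V_w\|_{C^m}\le C_m\exp(-T_0^{3/4}).
\end{equation}

\paragraph*{Splitting at level $k$.}
Let $V_{<k}$ be the sum of $V_w$ and of the levels below $k$. Since $W$ is Gevrey of order $2$, the derivatives of order $m$ of $V_{<k}$ are bounded by $(Ce^{T^{0.55}})^{m+1}m!^2$. Truncating its Fourier series at frequency $1/r$ therefore makes an error smaller than $\delta$ in $C^3$. Let $\widetilde U$ be the potential energy given by this trigonometric polynomial. Its derivatives up to order three are at most $T^C$ in the complex $r$-neighborhood of the real configurations. We write
\begin{equation}\label{split}
U=U_\xi+R,\qquad U_\xi=\widetilde U+(G_k^{\rm disc})^\sharp,\qquad\|R\|_{C^3}\le A^{1/2},
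\end{equation}
where $\xi$ is the list of the labels of level $k$. The remainder $R$ contains the ridges of level $k$. It is independent of the discs of level $k$ and of their labels.

\subsection{The Jacobi operator}

Along a trajectory $q(t)$ of a potential $U$, the \emph{Jacobi operator} is
\[
\J\varphi=\ddot\varphi+\nabla^2U(q(t))\varphi,
\]
acting on $Z$-valued functions. Its kernel consists of the \emph{Jacobi fields}, which describe $D\Phi^t$. Let $\gap(t)$ be the distance from $0$ to the spectrum of $\J$ on $L^2([0,t])$, with Dirichlet conditions. We write $\|\cdot\|$ for $L^2$ norms in time.

The symbol $\P$ refers to the random potential together with an independent initial condition $z$, uniform in $\Omega=\{|v|\le2\}$. Our main estimate is the following.

\begin{prop}\label{p:gap}
For $k\ge1$ and $1\le t\le T=T_k$, we have $\P(\gap(t)<\delta)\le CT^{-1/20}$.
\end{prop}

\subsection{Regular trajectories}\label{s:reg}

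From here to the end of Section~\ref{s:steer}, the level $k$ is fixed, and trajectories and Jacobi operators are those of $U_\xi$. Trajectories starting in $\Omega$ satisfy $|v|\le C$, and the first three derivatives of $U_\xi$ are at most $Cw^{-3}$.

The invariance of Lebesgue measure has two consequences, valid for each fixed potential.
\begin{itemize}
\item Suppose that a trajectory meeting a set $X$ must stay in a set $X'$ for a time $s\le1$. Then the probability of meeting $X$ before time $T+1$ is at most $CTs^{-1}\mathrm{Leb}(X'\cap\{|v|\le C\})$.
\item The mean number of passages through a piece of hypersurface before time $T+1$ is at most $CT$ times the flux through that piece.
\end{itemize}

We first show that an approximate Jacobi field cannot be tangent to all the curves $q_{ij}$.

\begin{lem}\label{l:obs}
There is a constant $\gamma_1$, independent of $\gamma_2$ and $\gamma_3$, such that the following holds outside an event of probability $C/T$. Let $1\le t\le T$, and let $\varphi\in H^2([0,t])$ vanish at $0$ and $t$, with $\|\varphi\|=1$ and $\|\J\varphi\|\le T^{-\gamma_1}$. Then there are a pair $(i,j)$ and a time interval of length $T^{-\gamma_1}$ on which
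\[
|\dot x_{ij}|\ge T^{-\gamma_1}\qquad\text{and}\qquad|\varphi_{ij}\wedge v_{ij}|\ge T^{-\gamma_1}.
\]
\end{lem}

\begin{proof}
Since $n\ge2$, we may assume that $|v|\ge T^{-C}$ on $[0,T]$. The equation for $\varphi$ gives $\|\varphi\|_{C^1}\le T^C$. Write $\varphi=\alpha v+\varphi'$ with $\varphi'\perp v$. The quantity
\[
\dot\varphi\cdot v-\varphi\cdot\dot v=\dot\alpha|v|^2-2\varphi'\cdot\dot v
\]
has derivative $\J\varphi\cdot v$. Hence $\dot\alpha$ equals a constant times $|v|^{-2}$, up to an error $T^C(\sup|\varphi'|+\|\J\varphi\|)$. As $\alpha(0)=\alpha(t)=0$, we obtain
\[
1=\|\varphi\|\le T^C(\sup|\varphi'|+\|\J\varphi\|).
\]
If $\gamma_1$ is large, it follows that $|\varphi\wedge v|\ge T^{-C_1}$ on some interval of length $T^{-C_1}$, with $C_1$ independent of $\gamma_1$.

Call a time \emph{degenerate} if some $|\dot x_{ij}|$ with $i\ne j$, or some $|v_{ij}\wedge v_{im}|$ with $i,j,m$ distinct, is smaller than $T^{-C_2}$. For $C_2$ large, Markov's inequality shows that the degenerate times have total measure less than $T^{-C_1}$, outside an event of probability $C/T$. So our interval contains a non-degenerate time.

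At that time, let $\sigma=\max|\varphi_{ij}\wedge v_{ij}|$. Then $\varphi_{ij}=\alpha_{ij}v_{ij}+O(T^C\sigma)$ for some scalars $\alpha_{ij}$. Summing around the triangles $(i,j,m)$ shows that all the $\alpha_{ij}$ agree up to $T^C\sigma$. Thus $|\varphi\wedge v|\le T^C\sigma$, and $\sigma\ge T^{-C}$. The Lipschitz bounds on $\varphi$ and $v$ give the required interval.
\end{proof}

Since $M\ge T^{3\gamma_1}$, the curve $q_{ij}$ crosses a slab during the middle third of this interval.

The linearized flow is stiff only during collisions. To exploit this, we introduce the \emph{clock}
\[
\tau(t)=t+\frac1w\int_0^t\sum_{i<j}\max\Big(0,\,2-\frac{\big||q_{ij}|-b\big|}{C_*w}\Big)ds,
\]
where $C_*-2$ bounds all the relative speeds. The mean of $\tau(T+1)$ is at most $CT$.

\begin{lem}\label{l:growth}
On a time interval where $\tau$ increases by at most $2L$, the linearized flow and its inverse have norm at most $T^{CL}$. The same holds for the linearized flow of $\widetilde U$ along any complex trajectory that stays within $r$ of the given one.
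\end{lem}

\begin{proof}
Cut the interval into pieces of length $w$. At most $2L+1$ pieces contain a time at which $\big||q_{ij}|-b\big|\le2w$ for some pair. On these the Hessian is $O(w^{-2})$, and the growth is at most $C/w$. On the other pieces the Hessian is bounded.
\end{proof}

A \emph{crossing} is the passage of some $q_{ij}$, with $(i,j)$ an ordered pair, through a slab. We number the crossings by $\nu=1,2,\dots$ in chronological order. We denote by $t_\nu$ the entry time and put $y_\nu=y_{ij}(t_\nu)$.

\begin{dfn}
The trajectory is \emph{regular} if there are at most $h^{-d}$ discs, the conclusion of Lemma~\ref{l:obs} holds, and the following conditions hold up to time $T+1$.
\begin{enumerate}
\item[(R1)] $\tau(T+1)\le T^{1.05}$.
\item[(R2)] At most one ordered pair at a time is within $\eta_0$ of a screen, and none is at time $0$. Such a pair satisfies $|\dot x_{ij}|\ge\eta_0$.
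\item[(R3)] Each $y_\nu$ lies in at least one disc of its screen. Its distance to the center of a disc of that screen never belongs to $[(1-2\eta)h,(1+2\eta)h]$.
\end{enumerate}
\end{dfn}

Condition (R1) fails with probability at most $CT^{-1/20}$. The screens are at distance $1/(2M)$ from their images under $x\mapsto-x$, so $(i,j)$ and $(j,i)$ are never near a screen together. Therefore (R2) fails with probability at most $CTw^{-3}M^2\eta_0$. We choose $\gamma_2$ so that this is at most $1/T$. Under (R2), there are at most $m_*=CT/\eta_0$ crossings. The points of the screens excluded by (R3) have mean area at most $CMT\eta+Me^{-cT}$. By the flux bound, (R3) fails with probability at most $1/T$ if $\gamma_3$ is large. We also require $m_*^2T^2\eta\le1$. Altogether, the trajectory is regular outside an event of probability $CT^{-1/20}$.

\section{Estimates for nearby crossings}\label{s:near}

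For a variation $\zeta$ of the labels, let $\B\zeta(t)=\nabla(\partial_\xi U_\xi\cdot\zeta)(q(t))$. A \emph{joint Jacobi field} is a pair $(\psi,\zeta)$ such that $\J\psi+\B\zeta=0$. These are the derivatives of the trajectory with respect to $(z,\xi)$, the discs being kept in place. If the crossing $\nu$ involves the pair $(i,j)$, we set
\[
Y_\nu(\psi)=\Big(\psi_{ij}^y-\frac{\psi_{ij}^x}{\dot x_{ij}}\,\dot y_{ij}\Big)(t_\nu),
\]
where the superscripts denote components. For a joint Jacobi field, this is the variation of $y_\nu$. The goal of this section is the following estimate.

\begin{prop}\label{p:near}
Outside an event of probability $CT^{-1/20}$, the trajectory is regular and has the following property. If two crossings $\nu'<\nu$ before time $T$ lie in a common disc, then every joint Jacobi field satisfies
\[
|Y_\nu(\psi)-Y_{\nu'}(\psi)|\le\sqrt h\,\Big(|\zeta|+\sup_{[0,t_\nu]}(|\psi|+|\dot\psi|)\Big).
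\]
\end{prop}

\subsection{Two lemmas on holomorphic functions}

Let $\I=[-1,1]^D$, and let $\D_\rho\subset\mathbb{C}^D$ be the polydisc of radius $\rho$ centered at $0$. We use the sup norm on $\mathbb{C}^D$. All holomorphic maps below are real at real points. Let $0<\epsilon<1/100$ and $\Lambda\ge\max(D,1/\epsilon)$. In this subsection, the constants are absolute.

\begin{lem}\label{l:cartan}
Let $F$ be holomorphic on $\D_2$, with $|F|\le e^\Lambda$. For all $u\in\I$ outside a set of relative measure $\epsilon$,
\[
|F(u')-F(u)|\le\epsilon(1+|F(u)|)\qquad\text{whenever } u'\in\mathbb{C}^D,\ |u'-u|\le\Lambda^{-C}.
\]
\end{lem}

\begin{proof}
By Cauchy's estimates on the lines through $0$, $F$ is within $\epsilon/8$ of a polynomial $P$ of degree $m\le C\Lambda$ on $\D_{3/2}$.

Let $g$ be a real polynomial of one variable, of degree at most $m$. Then $|g'|\le(m/s)|g|$ outside the $s$-neighborhoods of the real parts of its roots, hence outside a set of measure $2ms$. Now let $g$ take values in a Euclidean space, and let $\omega$ be a standard Gaussian vector in that space. At each point, with probability at least $1/2$, we have both $|\omega\cdot g'|\ge|g'|/10$ and $|\omega\cdot g|\le10|g|$. By Fubini's theorem, $|g'|\le(100m/s)|g|$ outside a set of measure $4ms$.

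Apply this to the tensors $\nabla^jP$, $j<m$, in each coordinate direction. Outside a set of relative measure $2m^2Ds$, their Euclidean norms satisfy
\[
|\nabla^{j+1}P(u)|\le(100m\sqrt D/s)\,|\nabla^jP(u)|\qquad\text{for all }j.
\]
Take $s=\epsilon/(2m^2D)$ and use Taylor's formula.
\end{proof}

\begin{lem}\label{l:straight}
Let $F$ be holomorphic on $\D_3$, with $|F|\le e^\Lambda$. Up to a set of relative measure $CD\epsilon$, the cube $\I$ is a union of sets $\Theta(\I)$ with disjoint interiors, where each $\Theta:\D_3\to\D_3$ is holomorphic and injective, and:
\begin{enumerate}
\item[(i)] the Jacobian of $\Theta$ varies on $\I$ by a factor at most $1+C\epsilon$;
\item[(ii)] $F\circ\Theta$ varies by at most $1$ on $\D_3$;
\item[(iii)] $|X|\le\Lambda^C\max\big(|d\Theta\cdot X|,|d(F\circ\Theta)\cdot X|\big)$ for all tangent vectors $X$ at points of $\I$.
\end{enumerate}
\end{lem}

\begin{proof}
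Apply Lemma~\ref{l:cartan} to the $D$ partial derivatives of $F$. Cut $\I$ into cubes of side $\Lambda^{-C}$, and keep those containing a point that is good for all of them. Rescale such a cube to $\I$. There are then real numbers $b_i$ such that $|\partial_iF-b_i|\le\epsilon(1+|b_i|)$ on $\D_3$. Assume that $|b_1|$ is the largest.

If $|b_1|\le1$, it suffices to subdivide again by a factor $20D$. Otherwise, use $(F,u_2,\dots,u_D)$ as coordinates. We have $|\partial_1F-b_1|\le2\epsilon|b_1|$ and $|\partial_iF|\le2|b_1|$. So this change of coordinates is injective, and its Jacobian is $b_1(1+O(\epsilon))$.

Tile the new coordinate space by cubes of half-side $\epsilon/D^2$. If the preimage of a tile meets $\I$, the bounds above allow us to solve for $u_1$ on the polydisc three times as large as the tile. The preimage of that polydisc has diameter $O(\epsilon/D)$. Discarding the tiles whose preimages meet the boundary of $\I$ thus costs a relative measure $O(\epsilon)$. The remaining tiles give the maps $\Theta$.
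\end{proof}

\subsection{Exploring the discs}

The discs are much smaller than the neighborhoods on which we shall work. To deal with this, we attach them to the trajectory.

Let $\Pi_1,\dots,\Pi_{m_*}$ be independent labelled Poisson processes of intensity $Th^{1-d}$ in the ball $B(0,2h)\subset\R^{d-1}$. Run the trajectory from $z$. When crossing $\nu$ begins, translate $\Pi_\nu$ to the point $y_\nu$ of its screen. Keep only the points that lie outside the balls $B(y_{\nu'},2h)$ of the earlier crossings of this screen. Under (R2), $y_{ij}$ moves by at most $h^2T^C$ during the crossing. Hence the points placed so far determine the potential along it.

Stop at time $T+1$, or as soon as (R2) or the bound on the speed fails. Then fill the unexplored part of the screens with an independent labelled Poisson process. At each step we have revealed a fresh Poisson process in a region determined by the past. So the resulting discs have the correct law and are independent of $z$.

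Call the outcome \emph{nice} if the trajectory is regular, each $\Pi_\nu$ has at most $T^2$ points, and
\[
\big||y_\nu+p-y_{\nu'}|-2h\big|>\eta h
\]
for all $p\in\Pi_\nu$ and all $\nu'<\nu$ on the same screen. Since $\Pi_\nu$ is independent of $y_1,\dots,y_\nu$, the last condition fails with probability at most $Cm_*^2T\eta$. Thus the outcome is nice outside an event of probability $CT^{-1/20}$.

We now condition on the other levels, on the filling process, and on the positions of the points in the $\Pi_\nu$. What remains random is $z$ and the labels of the $\Pi_\nu$. They form a point of a \emph{parameter space} of dimension $D\le T^C$, distributed according to Lebesgue measure.

The \emph{pattern} of a nice point records, for each crossing, which points of which $\Pi_\nu$ give the discs containing it. We shall use two observations.
\begin{enumerate}
\item[(P1)] Take two nice points with the same list of crossings, meaning the same pairs, screens and directions in the same order. Suppose that, for all $\nu,\nu'$ on a common screen, their two values of $(y_\nu-y_{\nu'})/h$ are both larger than $5$ in norm, or differ by less than $\eta$. Then the two points have the same pattern.
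\item[(P2)] By (R3), each cutoff $\beta$ equals $0$ or $1$ near each crossing. Once the pattern is known, the potential met by a nice point does not depend on the positions of the discs.
\end{enumerate}

\subsection{Proof of Proposition~\ref{p:near}}

Let $\rho=r^2T^{-C_1L}$ with $C_1$ large. We apply the lemmas above with $\epsilon=T^{-C_2}$ and $\Lambda=T^{C_3}$, where $C_2$ and then $C_3$ are large.

A \emph{cell} is a holomorphic map from $\D_3$ to the complexified parameter space that is injective on $\I$. Its \emph{points} are the images of the points of $\I$. We construct successive families of cells with disjoint interiors. A cell of stage $j$ comes with times $0=s_0<\dots<s_j\le T+1$, and satisfies the following.
\begin{enumerate}
\item[(a)] Its nice points have the same list of crossings and the same pattern up to time $s_j$. At that time, their pairs are at distance at least $r/2$ from the screens.
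\item[(b)] There are holomorphic functions $z_j$ and $y_\nu$ on $\D_3$ that give, at each nice point, the state at time $s_j$ and the earlier crossing points, together with their first derivatives. On $\D_3$, $z_j$ varies by at most $\rho$, the $y_\nu$ by at most $r$, and the labels by at most $1$.
\item[(c)] If a tangent vector $X$ at a nice point gives the joint Jacobi field $(\psi,\zeta)$, then
\[
|X|\le K_j\Big(|\zeta|+\max_{i\le j}(|\psi(s_i)|+|\dot\psi(s_i)|)\Big),\qquad K_j=\rho^{-1}T^{C(j+1)}.
\]
\item[(d)] Its Jacobian varies on $\I$ by a factor at most $1+j/T^2$.
\end{enumerate}
At stage $0$ we tile the parameter space by cubes of side $\rho/T$, and discard those that meet the boundary. Cells without nice points are always discarded, and a cell is finished once $s_j\ge T$.

Consider an unfinished cell of stage $j$, with a nice point $u_*$. Choose $s_{j+1}$ so that the clock of $u_*$ increases by an amount between $L$ and $2L$. If this would go beyond time $T$, we instead take $s_{j+1}\in[T,T+1]$, with increment at most $2L$. By (R2), we can arrange that the pairs of $u_*$ are at distance at least $r$ from the screens at time $s_{j+1}$.

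\paragraph*{Step 1: ignoring the discs.}
The discs contribute at most $ah^{-C}$ to the $C^3$ norm of the potential. By Lemma~\ref{l:growth} and the choice of $\rho$, the trajectories of $\widetilde U$ issued from $z_j(u)$, $u\in\D_3$, stay within $r^2$ of that of $u_*$ on $[s_j,s_{j+1}]$. By (R2), they reach the same slabs at nearby complex times, at points $\widetilde y_\nu(u)$ that are holomorphic in $u$.

The same estimate shows that all the nice points of the cell have the same list of crossings up to $s_{j+1}$. At these points, Gronwall's lemma gives
\begin{equation}\label{tilde}
|y_\nu-\widetilde y_\nu|\le\sqrt a,\qquad
|Y_\nu(\psi)-d\widetilde y_\nu\cdot X|\le\sqrt a\,\big(|\zeta|+|\psi(s_j)|+|\dot\psi(s_j)|\big).
\end{equation}
For the crossings before $s_j$, we put $\widetilde y_\nu=y_\nu$.

\paragraph*{Step 2: freezing the pattern.}
For $\nu,\nu'$ on a common screen, let $F_{\nu\nu'}=(\widetilde y_\nu-\widetilde y_{\nu'})/h$. We use the lift to $\R^{d-1}$ that is shortest at $u_*$. There are at most $T^C$ such functions, and they are bounded by $C/h$. Apply Lemma~\ref{l:cartan} to all their components. Cut $\I$ into cubes of side $\Lambda^{-C}$, and keep those containing a nice point that is good for all the components.

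On the cell obtained by rescaling such a cube, each $F_{\nu\nu'}$ varies by at most $C\epsilon(1+|F_{\nu\nu'}|)$. By \eqref{tilde} and (P1), all its nice points have the same pattern up to $s_{j+1}$.

Suppose that $\nu'<\nu$ lie in a common disc, with $s_j<t_\nu<s_{j+1}$. Then $|F_{\nu\nu'}|\le C$ on the whole polydisc of the new cell. Cauchy's estimate, (c) and \eqref{tilde} give, at its nice points,
\begin{equation}\label{neargoal}
|Y_\nu(\psi)-Y_{\nu'}(\psi)|\le\big(hT^CK_j+2\sqrt a\big)\Big(|\zeta|+\sup_{[0,t_\nu]}(|\psi|+|\dot\psi|)\Big).
\end{equation}

\paragraph*{Step 3: putting the discs back.}
Let $\widetilde\Phi$ be the flow of $\widetilde U$. For each new crossing $\nu$, we define a map $I_\nu$ on the complex $2r^2$-neighborhood of the state of $u_*$ at its time $t_\nu$. First follow $\widetilde\Phi$, for a small complex time, to the entry face of the slab. Then integrate the equations of motion across the slab with $x_{ij}$ as the independent variable, using the discs prescribed by the frozen pattern, with $\beta=1$. Finally follow $\widetilde\Phi$ backwards for the total time elapsed.

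The variable $x_{ij}$ is real in the second operation, and $|\dot x_{ij}|\ge\eta_0/2$. So $I_\nu$ is holomorphic in the state and in the labels, although $\chi$ is not analytic. It differs from the identity by at most $ah^{-C}$.

Starting from $z_j$, compose the maps $I_\nu$ with the flow $\widetilde\Phi$ over the real time intervals between them. This defines a holomorphic function $z_{j+1}$, which varies by at most $2r^2$, and holomorphic crossing points $y_\nu$. By (P2), they give the true values and first derivatives at every nice point of the cell.

\paragraph*{Step 4: straightening.}
Apply Lemma~\ref{l:straight} successively to the $2n$ coordinates of $2n(z_{j+1}-z_{j+1}(u_*))/\rho$. The resulting cells satisfy (a)--(d) at stage $j+1$.

\paragraph*{End of the proof.}
By (d), the nice points discarded during one stage have probability at most $T^C\epsilon\le T^{-2}$. During a stage, the clock increments of two nice points of the same cell differ by less than $1$. By (R1), a nice point is therefore finished or discarded after at most $CT^{0.55}$ stages. For these values of $j$,
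\[
\log K_j\le2T^{0.6}+CT^{0.55}\log T,
\]
which is negligible compared with $\log(1/h)$. So the prefactor in \eqref{neargoal} is at most $\sqrt h$. Every joint Jacobi field comes from a tangent vector $X$, since the labels of discs that are not crossed play no role. This proves Proposition~\ref{p:near}.\qed

\section{Proof of Theorem~\ref{main}}\label{s:proof}

\subsection{Steering the trajectory}\label{s:steer}

We denote by $H_0^2([0,t])$ the space of $H^2$ functions that vanish with their first derivative at both ends, and we extend them by zero. Suppose that, for some $\sigma\le1$,
\begin{equation}\label{nondeg}
\|\J\varphi\|+|\B^*\varphi|\ge\sigma\|\varphi\|\qquad\text{for all }\varphi\in H_0^2([0,t]),
\end{equation}
where $w\le t\le T$. By duality and the equation itself, every $f\in L^2([0,t])$ can then be written as
\begin{equation}\label{solve}
f=\J\psi+\B\zeta,\qquad\|\psi\|_{C^1}+|\zeta|\le T^C\sigma^{-1}\|f\|.
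\end{equation}
No boundary condition is imposed on $\psi$.

\begin{lem}\label{l:steer}
If the trajectory has the properties stated in Proposition~\ref{p:near}, then \eqref{nondeg} holds with $t=T$ and $\sigma=a^2$.
\end{lem}

\begin{proof}
Choose times $0=s_0<\dots<s_J=T$ with clock increments between $L$ and $2L$. Then $J\le T^{0.55}$. Let $\kappa=T^{-C_1}$ with $C_1$ large. We prove by induction that \eqref{nondeg} holds on $[0,s_j]$ with $\sigma_j=a\kappa^j$. This suffices, since $\kappa^J\ge a$. For $j=1$ it follows from Lemma~\ref{l:growth}.

Assume that it holds for $j$, and let $\varphi\in H_0^2([0,s_{j+1}])$ satisfy $\|\varphi\|=1$ and $\|\J\varphi\|+|\B^*\varphi|<\kappa\sigma_j$. Then $\|\varphi\|_{C^1}\le T^C$. Applying Lemma~\ref{l:growth} backwards from $s_{j+1}$, we get
\begin{equation}\label{tail}
|\varphi|\le\sqrt a\qquad\text{on }[s_j,s_{j+1}].
\end{equation}
By Lemma~\ref{l:obs}, there is a crossing $\nu_0$ such that $|Y_{\nu_0}(\varphi)|\ge T^{-2\gamma_1}$. By \eqref{tail}, it takes place before $s_j$. By (R3), it lies in some disc $\iota$.

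Apply \eqref{solve} on $[0,s_j]$ to $f=\J\varphi$, and subtract the solution from $\varphi$. We obtain a joint Jacobi field $(\psi,\zeta)$ with $\|\psi-\varphi\|_{C^1}+|\zeta|\le T^C\kappa$ on this interval. Proposition~\ref{p:near} then shows that all the crossings $\nu$ of the disc $\iota$ before time $s_j$ satisfy
\begin{equation}\label{same}
|Y_\nu(\varphi)-Y_{\nu_0}(\varphi)|\le T^C(\kappa+\sqrt h)\le\tfrac12|Y_{\nu_0}(\varphi)|,
\end{equation}
provided that $C_1$ is large enough.

Let $e=Y_{\nu_0}(\varphi)/|Y_{\nu_0}(\varphi)|$. Let $\zeta_0$ be the unit vector that changes only the label of $\iota$, in the direction of the function
\[
f(y)=\sum_\alpha e^\alpha\sin2\pi(y^\alpha-y_{\nu_0}^\alpha).
\]
On the disc, $f=O(h)$ and $\nabla f=2\pi e+O(h)$. Write $\chi_h=h^{-2}\chi((x_{ij}-x_m)/h^2)$, and drop the indices $ij$. A crossing $\nu$ of $\iota$ contributes to $\langle\B\zeta_0,\varphi\rangle$ the amount
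\begin{align*}
a\int\Big(\frac{\dot\chi_h}{\dot x}\,\varphi^xf+\chi_h\,\nabla f\cdot\varphi^y\Big)dt
&=a\int\chi_h\Big(\nabla f\cdot\Big(\varphi^y-\frac{\varphi^x}{\dot x}\dot y\Big)-f\,\frac d{dt}\frac{\varphi^x}{\dot x}\Big)dt\\
&=\frac{2\pi a\;e\cdot Y_\nu(\varphi)}{|\dot x(t_\nu)|}+O(ahT^C).
\end{align*}
By \eqref{same}, the main terms are positive for all the crossings before $s_j$. By \eqref{tail}, the later ones contribute at most $a^{3/2}h^{-C}$ in total. Hence $|\B^*\varphi|\ge caT^{-2\gamma_1}>\kappa\sigma_j$, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{p:gap}}

We return to the full potential $U=U_\xi+R$ of \eqref{split}. Fix the other levels and the positions of the discs of level $k$, assuming that there are at most $h^{-d}$ of them. Then $R$ depends only on the ridge coefficients $\theta$.

Let $\mathcal{P}$ be the product of $\Omega$ with the cube of all the labels, with its normalized Lebesgue measure. Let $\mathcal{G}\subset\mathcal{P}$ be the set of points at distance at least $a$ from the boundary whose $U_\xi$-trajectory has the properties stated in Proposition~\ref{p:near}. The mean measure of $\mathcal{P}\setminus\mathcal{G}$ is at most $CT^{-1/20}$.

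\paragraph*{Step 1: compensating for the remainder.}
As in the proof of Kac--Rice formulas by double fibration (see for example \cite[Sect.~4.1]{Let}), we work on an incidence manifold of paths and parameters. Cut $[0,T]$ into $m$ equal steps of length between $w^2$ and $2w^2$. For $s\in[0,1]$, let $\Phi_{\xi,s}$ be the flow of $U_\xi+sR$ over one step. Define, in flat coordinates,
\[
E^s(z_0,\dots,z_m,\xi)=\big(z_{i+1}-\Phi_{\xi,s}(z_i)\big)_{0\le i<m}.
\]
The zero set of $E^s$ consists of the trajectories of $U_\xi+sR$. The map $(z_0,\dots,z_m,\xi)\mapsto(z_0,\xi,E^s)$ preserves volume. The number of variables, and the first two derivatives of $E^s$, are bounded by $1/a$.

At the trajectory of a point of $\mathcal{G}$, the differential $DE^0$ has a right inverse of norm at most $a^{-C}$. Indeed, to realize prescribed values $(e_i)$, take on the $i$-th step the cubic polynomial $\varphi_i$ whose Cauchy data are $0$ at the left end and $e_i$ at the right end. Then use Lemma~\ref{l:steer} to solve \eqref{solve}, with $f=\J\varphi_i$ on that step. The same bound holds for $DE^s$, for all $s\in[0,1]$, within a distance $a^{C'}$ of these trajectories.

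Consider, on the open set where $DE^s$ is onto, the vector field
\[
\mathcal{X}_s=-(DE^s)^*\big(DE^s(DE^s)^*\big)^{-1}\partial_sE^s.
\]
In the neighborhood above, it is at most $a^{-C}A^{1/2}$ in $C^1$ norm. So its flow from $s=0$ to $s=1$ is defined near the trajectories of $\mathcal{G}$, and has Jacobian $1+O(A^{1/3})$. This flow is injective and keeps the value of $E^s$ constant. In the coordinates $(z_0,\xi,E^s)$, it therefore induces an injective map
\[
\Psi_\theta:\mathcal{G}\to\mathcal{P}
\]
with Jacobian $1+O(A^{1/3})$. The trajectory of $\Psi_\theta(z,\xi)$ for the full potential stays within $A^{1/3}$ of the $U_\xi$-trajectory of $z$ up to time $T$.

We also need the dependence on $R$. If $R$ varies in a direction $G$, the derivative of $\mathcal{X}_s$ is at most $a^{-C}(\|G\|_{C^1}+\|G\|_{C^2}\|R\|_{C^1})$. By Gronwall's lemma in $s$, the derivatives of the new trajectory and of the new labels are also at most
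\begin{equation}\label{param}
a^{-C}\big(\|G\|_{C^1}+\|G\|_{C^2}\|R\|_{C^1}\big).
\end{equation}

\paragraph*{Step 2: the Wegner estimate.}
Fix $(z,\xi)\in\mathcal{G}$. Let $\J_\theta$ be the Dirichlet Jacobi operator on $[0,t]$ of the full potential, along the trajectory of $\Psi_\theta(z,\xi)$.

For each crossing $\nu$ of the $U_\xi$-trajectory, choose an orthonormal basis of $v_{ij}(t_\nu)^\perp\subset\R^d$. For each vector $e'$ of this basis, choose a ridge $(p,e)$ within $\ell^2$ of $(q_{ij}(t_\nu),e')$. Let $S$ be the set of the chosen ridges. It does not depend on $\theta$, and $|S|\le T^C$.

We move $\theta$ in the direction $\mathbf{1}_S$, which moves $R$ in the direction $G=A\sum_Sg_{p,e}^\sharp$. By \eqref{ridge} and \eqref{param}, the derivative of $\J_\theta$ is the multiplication operator
\[
\J_\theta'=\nabla^2G(q(\cdot))+O(a^{-C}A\ell).
\]

Let $\varphi$ be a normalized eigenfunction of $\J_\theta$ with eigenvalue in $[-2\delta,2\delta]$. It satisfies the hypotheses of Lemma~\ref{l:obs} for the $U_\xi$-trajectory. So there are a crossing $\nu$ and one of its ridges $(p,e)$ such that $|e\cdot\varphi_{ij}(t_\nu)|\ge T^{-C}$. This ridge is tangent to the curve $q_{ij}$ at time $t_\nu$, up to $O(\ell^2)$. Hence $|u_{p,e}(q_{ij})|\le\ell$ on an interval of length $T^{-C}\sqrt\ell$ around $t_\nu$. The main term in \eqref{ridge} is non-negative for all ridges, pairs and times. We obtain
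\[
\langle\J_\theta'\varphi,\varphi\rangle\ge AT^{-C}\sqrt\ell-a^{-C}A\ell\ge A\ell.
\]

Order the eigenvalues of $\J_\theta$. Along a line with direction $\mathbf{1}_S$, each of them is Lipschitz, and increases with speed at least $A\ell$ while it lies in $[-2\delta,2\delta]$. Only the first $T^C$ eigenvalues can enter this interval. So the parameters on the line for which $\gap(t)<\delta$ have measure at most $T^C\delta/(A\ell)$. By Fubini's theorem, the set of all such $\theta$ has measure at most $|S|T^C\delta/(A\ell)\le1/T$.

\paragraph*{Step 3.}
For each $\theta$, the measure of $\mathcal{P}\setminus\Psi_\theta(\mathcal{G})$ exceeds that of $\mathcal{P}\setminus\mathcal{G}$ by at most $O(A^{1/3})$. On $\Psi_\theta(\mathcal{G})$ we change variables, integrate over $\theta$ and use Step~2. This proves Proposition~\ref{p:gap}.\qed

\subsection{The first scale}\label{s:first}

\begin{prop}\label{p:first}
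If $c_0$ is small enough, then for every $\eps>0$ there is $c>0$ with the following property. For $w$ small and every realization of $V$, the $(n-1)$-th largest singular value of $D\Phi^{T_0}$ is at least $e^{cT_0}$ on a set of $\mu_V$-measure at least $1-\eps$.
\end{prop}

We recall some facts on hard balls of diameter $b$. Their linearized flow preserves the spaces $\mathcal{N}=v^\perp\times v^\perp\subset Z\times Z$. A binary collision with normal relative speed $u$ acts by
\[
(\psi,\dot\psi)\mapsto\big(\mathsf{S}\psi,\mathsf{S}(\dot\psi+\Gamma\psi)\big),
\]
where $\mathsf{S}$ is orthogonal, $\Gamma$ is symmetric and non-negative, and $\|\Gamma\|\le C/u$ (see \cite{SC}). Almost every trajectory has finitely many collisions in finite time, all binary and non-grazing. Sim\'anyi's theorem \cite{Sim} states that, for almost every trajectory, all the Lyapunov exponents on $\mathcal{N}$ are non-zero.

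\begin{lem}\label{l:coll}
Suppose that a pair reaches distance $b$ with normal speed $u\ge T_0^{-3/5}$, while all the other pairs are at distance at least $b+T_0^{-2}$. Then, over the next $\sqrt w$ units of time, the state and the linearized flow undergo the hard ball collision up to an error $w^{1/3}$.
\end{lem}

\begin{proof}
First take $V=V_w$. Write $|q_{ij}|=b+wx$, rescale time by $w$, and let $\omega=q_{ij}\wedge v_{ij}$, which is conserved. Then
\[
x''=-2W'(x)+w|\omega|^2(b+wx)^{-3},\qquad x(0)=0,\quad x'(0)=-u.
\]
In our energy window $W\le3/2$, and there $-W'\ge2W$. When $|x'|\le u/2$, conservation of energy gives $W\ge cu^2$, hence $x''\ge cu^2$. So the solution returns to $x=0$, with speed $u$, after a time at most $C/u$.

The planar vector field $(x',x'')$ preserves area, has bounded derivative, and its norm lies between $cu^2$ and $C$ along this solution. In the frame formed by this vector field and its suitably normalized perpendicular, the linearized flow is triangular and unipotent. Its norm is therefore at most $Cu^{-C}$. It follows that the rescaled duration, and the integral $\Sigma$ of $(b+wx)^{-2}$ over the collision, have $C^1$ norm at most $Cu^{-C}$ as functions of the entry state.

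The true duration is $w$ times the rescaled one. The relative exit state is obtained by the specular reflection followed by the rotation generated by $w\Sigma\,\omega$. Thus the passage from entry to exit is $Cwu^{-C}$-close to the hard ball collision in $C^1$. The remaining free flight adds an error $C\sqrt w\,u^{-C}$.

Finally, by Gronwall's lemma, replacing $V_w$ by $V$ changes the result by at most $w^{-C}e^{C/u}\|V-V_w\|_{C^2}$. This is negligible by \eqref{small}. The total error is less than $w^{1/3}$ if $c_0$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:first}]
Call a time \emph{free} if all the pairs are then at distance at least $b+T_0^{-2}$. By the two invariance bounds of Section~\ref{s:reg}, the following holds outside a set of measure $CT_0^{-1/5}$. The times $0$ and $T_0$ are free, two pairs are never simultaneously closer than $b+T_0^{-2}$ during $[0,T_0]$, and all the collisions in this interval have normal speed at least $T_0^{-3/5}$. Then Lemma~\ref{l:coll} applies to every collision. The collisions are separated from each other, and from the free times, by flights of length at least $T_0^{-3}$.

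Consider the linear Poincar\'e flow, that is, the cocycle obtained by compressing $D\Phi^t$ to the orthogonal complement of $\nabla H$ and of the Hamiltonian vector field. Its singular values are at most the corresponding ones of $D\Phi^t$. Outside collisions, its fibers agree with $\mathcal{N}$ up to an error controlled by \eqref{small}. Set
\[
Q_t(\psi,\dot\psi)=\psi\cdot\dot\psi+T_0^{-2}(1+t/T_0)|\psi|^2.
\]
A hard ball collision does not decrease $Q_t$. In a free flight,
\[
\frac{d}{dt}Q_t\ge\tfrac12T_0^{-3}\big(|\psi|^2+|\dot\psi|^2\big).
\]
Cut the flights into pieces of length between $T_0^{-3}$ and $1$. Each piece increases $Q_t$ by at least $cT_0^{-6}$ times the squared norm of the vector. The errors due to \eqref{small}, and to a collision following this piece, are at most $T_0^Cw^{1/3}$ times this squared norm. We fix $c_0$ so small that the gain dominates. Then $Q_t$ does not decrease along the linear Poincar\'e flow between two free times that are at least $1$ apart.

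For hard balls, the increment of $\psi\cdot\dot\psi$ over $[0,t]$ is a quadratic form on $\mathcal{N}$. It is non-decreasing in $t$ and at least $\int_0^t|\dot\psi|^2$. A vector in its kernel for all $t$ has $\dot\psi=0$ and constant norm. By Sim\'anyi's theorem, this form is therefore positive definite for large $t$, almost everywhere.

We can thus choose $t_*\ge1$ and a compact set $X_*$, independent of $w$, such that $\mu_V(X_*)\ge1-\eps/4$ for small $w$ and the following holds on $X_*$. The hard ball trajectory on $[0,t_*]$ has only binary, non-grazing collisions, none of them at the endpoints, and the increment is uniformly positive definite. By Lemma~\ref{l:coll}, there is $c'>0$ such that, for small $w$, a block of length $t_*$ starting in $X_*$ multiplies the positive values of $Q_t$ by at least $1+c'$.

By invariance and Markov's inequality, at least half of the blocks $[jt_*,(j+1)t_*]\subset[0,T_0]$ start in $X_*$, outside a set of measure $\eps/2$. At time $0$, the form $Q_0$ is at least one third of the squared norm on a subspace of dimension $n-1$, close to $\{\dot\psi=\psi\perp v\}$. Since $Q_{T_0}$ is at most the squared norm, this subspace is expanded by $e^{cT_0}$.
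\end{proof}

\subsection{Conclusion of the proof}\label{s:concl}

Let
\[
F_t=\log\|\wedge^nD\Phi^t\|-\log\|\wedge^{n-2}D\Phi^t\|.
\]
This is the logarithm of the product of the singular values of ranks $n-1$ and $n$. Both are at least $1$, because $D\Phi^t$ is symplectic. By Oseledets' theorem, $F_t/t\to\lambda_{n-1}+\lambda_n=\lambda_{n-1}$ almost everywhere.

\begin{lem}\label{l:add}
Let $2\le2t\le T_k$. If the Dirichlet Jacobi operators on $[0,t]$, $[t,2t]$ and $[0,2t]$ have no eigenvalue in $(-\delta,\delta)$, then
\[
F_{2t}\ge F_t+F_t\circ\Phi^t-C\log(1/\delta).
\]
\end{lem}

\begin{proof}
For one of these intervals, let $\left(\begin{smallmatrix}\mathsf{A}&\mathsf{B}\\\mathsf{C}&\mathsf{D}\end{smallmatrix}\right)$ be the matrix of the linearized flow in the variables $(\psi,\dot\psi)$. The gap implies that a Jacobi field is determined by its two boundary values, and that its boundary derivatives are at most $\delta^{-2}$ times these values. The minors of the matrix are the Pl\"ucker coordinates of its graph, and $\pm\det\mathsf{B}$ is the coordinate corresponding to the boundary values. Hence all the minors are at most $\delta^{-C}|\det\mathsf{B}|$.

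Use the indices $1$ and $2$ for the two halves, and no index for the whole interval. Then
\[
\mathsf{B}=\mathsf{B}_2\,\mathsf{J}\,\mathsf{B}_1,\qquad\mathsf{J}=\mathsf{B}_2^{-1}\mathsf{A}_2+\mathsf{D}_1\mathsf{B}_1^{-1}.
\]
Consider a continuous field that is Jacobi on each half, vanishes at $0$ and $2t$, and equals $y$ at time $t$. The jump of its derivative at $t$ is $-\mathsf{J}y$. The gap on $[0,2t]$ therefore gives $\|\mathsf{J}^{-1}\|\le\delta^{-2}$. It follows that $\|\wedge^nD\Phi^{2t}\|$ is at least $\delta^C$ times the product of the corresponding norms for the two halves. The norm of $\wedge^{n-2}$ is submultiplicative, and the lemma follows.
\end{proof}

Let $c$ be given by Proposition~\ref{p:first}, and set
\[
m(t)=\int\min(c,F_t/t)\,d\mu_V,
\]
so that $m(T_0)\ge c(1-\eps)$. Let $t=2^jT_0$, and let $k\ge1$ be such that $T_{k-1}<2t\le T_k$. Then $\log(1/\delta)=T_{k-1}^{0.84}$. The function $\min(c,\cdot)$ is concave and $\mu_V$ is invariant. So Lemma~\ref{l:add} gives
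\[
m(2t)\ge m(t)-CT_{k-1}^{-0.16}-2c\,\mu_V(\gap(t)<\delta)-c\,\mu_V(\gap(2t)<\delta).
\]
The measure $\mu_V$ is at most a constant times Lebesgue measure on $\Omega$. By Proposition~\ref{p:gap}, the expectation of the sum over $j$ of all these losses is at most
\[
C(1+c)\sum_{k\ge1}\big(T_{k-1}^{-0.16}+T_k^{-1/20}\big)\log T_k,
\]
which tends to $0$ as $w\to0$. Hence, with probability tending to $1$,
\[
\int\min(c,\lambda_{n-1})\,d\mu_V=\lim_{j\to\infty}m(2^jT_0)\ge c(1-2\eps).
\]
This implies $\mu_V(\lambda_{n-1}<c/2)\le4\eps$. After renaming $\eps$ and $c$, we obtain the first assertion of Theorem~\ref{main}. The second follows from \eqref{small}.\qed

\section{Proofs of the corollaries}\label{s:cor}

By Sard's theorem, almost every energy level is a compact smooth manifold without equilibria. The measure $\mu_V$ is an average of the microcanonical measures $\mu_E$ of these levels, with respect to an absolutely continuous measure on $[\frac12,1]$. Each $\mu_E$ is smooth and invariant.

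\subsection{Proof of Corollary~\ref{c:ent}}

Pesin's formula \cite{Pes,BP} states that the entropy of a $C^2$ diffeomorphism of a compact manifold, for a smooth invariant probability measure, is the integral of the sum of the positive exponents. Apply it on each regular level and average over $E$. The entropy of $\mu_V$ is then $\int(\lambda_1+\dots+\lambda_{n-1})\,d\mu_V$, which is at least $(1-\eps)(n-1)c$.\qed

\subsection{Proof of Corollary~\ref{c:erg}}

By averaging, $\mu_E(\lambda_{n-1}\ge c)\ge1-\eps$ for a set of energies of positive measure. On such a level and on the set $\{\lambda_{n-1}>0\}$, the only zero exponent is that of the flow direction. By Pesin's ergodic decomposition theorem for flows \cite{Pes,BP}, this set is, up to a null set, a countable union of ergodic components of positive measure.\qed

\end{document}
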